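# The Finkelberg–Mirković theorem and the intersection cohomology of Drinfeld's compactifications over the integers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Finkelberg and Mirković proved a sheaf-theoretic Satake isomorphism for quasimap spaces. They used complex coefficients and assumed a parity conjecture. We prove both the isomorphism and the parity statement over $\mathbb Z$, and over fields of every characteristic. This settles the bad-characteristic case of the stalk computation, which Achar, Dhillon and Riche left open. We also prove the isomorphism and compute the integral IC sheaf of $\widetilde{\mathrm{Bun}}_P$ for every parabolic $P$. Its stalks have no torsion at good primes, but can have torsion at bad primes.

## 1. Introduction

### 1.1. Setting

We work in either of two settings.

* The ground field is $\mathbb C$, sheaves are in the classical topology, $R=\mathbb Z$, and $k$ is any field.
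* The ground field is algebraically closed, sheaves are étale, $R=\mathbb Z_\ell$ with $\ell$ invertible, and $k$ is a finite extension of $\mathbb F_\ell$ or $\mathbb Q_\ell$.

Functors on sheaves are derived. We ignore Tate twists and universal homeomorphisms. We write $\mathrm{IC}$ for the intersection complex over $R$, for the usual perverse t-structure, and $\mathrm{IC}_k$ for the one over $k$.

Let $G$ be connected reductive with simply connected derived group. Fix a parabolic and a Borel subgroup, $P=MU\supset B=TN$. For a coweight $\mu$, let $\bar\mu$ be its image in $\pi_1(M)$, called its *degree*. Put
$$h(\mu)=\langle2\rho_M,\mu\rangle,\qquad d(\mu)=\langle 2\rho-2\rho_M,\mu\rangle .$$
The number $d(\mu)$ depends only on $\bar\mu$. Let $\Theta\subset\pi_1(M)$ be the free monoid generated by the simple coroots outside $M$, with its usual order.

Let $\check G\supset\check M\check U$ be the dual groups over $R$, and let $\check{\mathfrak u}=\operatorname{Lie}\check U$. Representations of $\check M$ are graded by degree. Let $\mathrm{Kos}(\theta)$ be the set of multisets $K$ of weights of $\check{\mathfrak u}$ with total degree $\theta$, and let $\#K$ be the cardinality of $K$.

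Let $X$ be a smooth connected projective curve. Drinfeld's stack $\widetilde{\mathrm{Bun}}_P$ classifies triples $(\mathcal E_G,\mathcal E_M,\kappa)$. Here $\kappa$ is a system of injections of coherent sheaves $(E^U)_{\mathcal E_M}\to E_{\mathcal E_G}$, for $E\in\operatorname{Rep}G$, satisfying the Plücker relations [BG].

A point $y$ has a *saturation*, which is a $P$-reduction of $\mathcal E_G$. Let $b(y)$ be the dimension of $\mathrm{Bun}_P$ at the saturation. The bundle $\mathcal E_M$ differs from the $M$-bundle of the saturation at finitely many points. Its relative positions there are $M$-dominant coweights $\nu_1,\dots,\nu_r$ with $\bar\nu_i\in\Theta\smallsetminus0$. We call them the *defects* of $y$.

For $\theta\in\Theta$, the zastava space of the curve $\mathbb A^1$ comes with maps [BFGM]
$$Z^\theta\xrightarrow{\ \pi\ }\mathrm{Mod}^\theta\longrightarrow\mathbb A^\theta .$$
Here $\mathbb A^\theta$ is the space of coloured divisors, and $\mathrm{Mod}^\theta$ is the space of positive modifications of the trivial $M$-bundle. The map $\pi$ has a canonical section $s$. The fibre of $\mathrm{Mod}^\theta$ over $0=\theta\cdot0$ is a projective variety $\mathrm{Gr}_M^{+,\theta}\subset\mathrm{Gr}_M$. Let $s_0:\mathrm{Gr}_M^{+,\theta}\to Z^\theta$ be the restriction of $s$, and put
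$$C_\theta=s_0^*\mathrm{IC},\qquad C^!_\theta=s_0^!\mathrm{IC}.$$

Write $\mathcal S_G$ and $\mathcal S_M$ for the geometric Satake equivalences, from representations to perverse sheaves. Fix $x\in X$, and let $Y\supset\widetilde{\mathrm{Bun}}_P$ be the ind-stack in which $\kappa$ may have poles at $x$. Modifying $\mathcal E_G$ or $\mathcal E_M$ at $x$ gives convolutions $V\star_G\mathrm{IC}$ and $W\star_M\mathrm{IC}$ on $Y$. They are normalised in §6.

### 1.2. Previous results

With coefficients of characteristic zero, the theory is complete.

* [FM, Theorem 13.2] decomposes $V\star_G\mathrm{IC}$ according to the weight spaces of $V$, for $P=B$ and $X=\mathbb P^1$. It assumes the parity conjecture [FM, 10.7.4], later proved in [FFKM].
* Braverman and Gaitsgory [BG] proved the convolution formula for all $X$ and $P$.
* The stalks were computed for all $X$ and $P$ in [BFGM].

With modular coefficients, the best result I know is due to Achar, Dhillon and Riche [ADR]. They compute the stalks for $P=B$ **when the bad primes of $G$ are invertible in the coefficients**. Their proof uses the Mirković–Vilonen conjecture, which is false at bad primes. They state that the answer in bad characteristic is unknown. They also expect the parabolic formulas to remain valid in good characteristic. Riche and Situ [RS] have since developed a related theory of modular parabolic semi-infinite sheaves, which we do not use.

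### 1.3. New results

**Theorem 1.** *Let $V$ be a representation of $\check G$ that is finitely generated over $R$, or finite-dimensional over $k$. Then $V\star_G\mathrm{IC}$ is perverse, and there is an isomorphism, natural in $V$,*
$$V\star_G\mathrm{IC}\;\cong\;(V|_{\check M})\star_M\mathrm{IC}.$$
*For $P=B$ the right side is $\bigoplus_\mu V_\mu\otimes\mathrm{IC}_\mu$, where $\mathrm{IC}_\mu$ is the IC sheaf of the locus with defect $\geq\mu$ at $x$.*

Take $P=B$, $X=\mathbb P^1$ and $k=\mathbb C$, and restrict to the trivial $G$-bundle. Up to the sign convention for coweights, this gives the identity on quasimap spaces to which [FM, Theorem 13.2] is reduced.

**Theorem 2.** *With no restriction on the characteristic of $k$:*

1. *On $Z^\theta$ and on $\widetilde{\mathrm{Bun}}_P$, the complex $\mathrm{IC}$ is Verdier self-dual and $\mathrm{IC}\otimes_Rk\cong\mathrm{IC}_k$. In particular $C_\theta\cong\mathbb DC_\theta^!$.*
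2. *The odd perverse cohomology of $C^!_\theta$ vanishes, and*
$${}^pH^{2n}(C^!_\theta)\cong\mathcal S_M\big((\operatorname{Sym}^n\check{\mathfrak u})_\theta\big).$$
3. *If $y\in\widetilde{\mathrm{Bun}}_P$ has defects $\nu_1,\dots,\nu_r$, then*
$$\mathrm{IC}_y\cong\Big(\bigotimes_i(C_{\bar\nu_i})_{t^{\nu_i}}\Big)[b(y)].$$

Here $\operatorname{Sym}^n$ means the coinvariants of the symmetric group on the $n$-th tensor power.

**Corollary 3.**

1. *For $P=B$, all stalks are free and concentrated in one parity:*
$$\mathrm{IC}_y\cong\bigoplus_{(K_i)\in\prod_i\mathrm{Kos}(\nu_i)}R\Big[b(y)+2\sum_i\#K_i\Big].$$
*Hence the stalk dimensions of $\mathrm{IC}_k$ are the same for every $k$.*
2. *Over $\mathbb C$, for any $P$, the stalks of $\mathrm{IC}$ have no $p$-torsion if $p$ is good for $G$.*
3. *Over $\mathbb C$, for $G=\mathrm{Sp}_4$ and $P$ the stabiliser of a line, some stalk has $2$-torsion.*

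We do not prove the categorical equivalence conjectured in [FM, §1.5]. We also do not treat the other compactification $\overline{\mathrm{Bun}}_P$ for $P\ne B$.

**Method and credit.** Induction by factorisation and contraction comes from [BFGM], and the dimension counts in §6 follow [FM, BG]. Those papers use the decomposition theorem, which is unavailable here. We use instead the fact that $R[\check U]$ is a polynomial ring. It lets us split a hyperbolic restriction of $\mathrm{IC}$ explicitly into pushforwards of constant sheaves on affine spaces. In characteristic zero, the link between fusion of cycles and the ring $\mathbb C[\check N]$ is known; see [FFKM, BKK, Ga]. Section 4 proves the integral, $\check M$-equivariant version that we need.

## 2. Standard inputs

### 2.1. Geometric Satake

We use the following facts for both $G$ and $M$; see [MV, BR].

Let $\mathrm{Gr}^\lambda$, $S^\lambda$ and $S_-^\lambda$ be the orbits of $t^\lambda$ under $G[[t]]$, $N((t))$ and $N^-((t))$. Call a complex *spherical* if its perverse cohomology sheaves are $G[[t]]$-equivariant.

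**(S1)** For dominant $\lambda$, the set $S^\mu\cap\mathrm{Gr}^\lambda$ is empty unless $\mu\le\lambda$, and it has dimension at most $\langle\rho,\lambda+\mu\rangle$. Also $\dim(S^\mu\cap S_-^{\mu'})\le\langle\rho,\mu-\mu'\rangle$. For dominant $\lambda,\lambda',\nu$, the fibres of $\mathrm{Gr}^\lambda\tilde\times\mathrm{Gr}^{\lambda'}\to\mathrm{Gr}$ over $\mathrm{Gr}^\nu$ have dimension at most $\langle\rho,\lambda+\lambda'-\nu\rangle$.

**(S2)** The weight functor
$$F=\bigoplus_\mu R\Gamma_c(S^\mu,-)[\langle2\rho,\mu\rangle]$$
is t-exact and conservative on spherical complexes, and $F\mathcal S_G(V)=V$. The standard sheaf $\mathcal J_\lambda={}^pH^0(j_!R_{\mathrm{Gr}^\lambda}[\dim\mathrm{Gr}^\lambda])$ corresponds to the Weyl module $V(\lambda)$ with extreme weight $\lambda$.

**(S3)** For $R$-free representations $V_1,\dots,V_n$ there is a fusion product $\mathcal S_G(V_1,\dots,V_n)$ on the Beilinson–Drinfeld Grassmannian over $\mathbb A^n$. It is universally locally acyclic over $\mathbb A^n$. Its shift by $[n]$ is perverse, and is the intermediate extension of the external product from the locus of distinct points. Its fibre at $0$ is $\mathcal S_G(\bigotimes V_i)$. The relative weight functor sends it to the constant sheaf $\bigotimes V_i$, compatibly with factorisation.

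**(S4)** Consider $\mathrm{Gr}_G\xleftarrow{p}\mathrm{Gr}_P\xrightarrow{q}\mathrm{Gr}_M$, where $p$ is bijective on points. Let $\mathrm{CT}$ be $q_!p^*$, shifted by $[d(\theta)]$ in degree $\theta$. It corresponds to restriction from $\check G$ to $\check M$, compatibly with fusion and with $F$.

We also use the relative weight functor of $M$, from complexes on $\mathrm{Mod}^\theta$ to complexes on $\mathbb A^\theta$. It commutes with $*$-pullback and finite pushforward in the base, and with tensoring by complexes from the base. On $T$-equivariant complexes, Braden's theorem [Br, Ri] rewrites it using $!$-restriction and $*$-pushforward along the repelling sets. So on such complexes it also commutes with $!$-restriction in the base.

### 2.2. Zastava spaces

We use the following geometry from [BFGM, §§2, 3, 5].

**(Z1)** The locus $\mathring Z^\theta$ without defect is open, dense and smooth of dimension $d(\theta)$. Over disjoint divisors, the spaces $Z^\theta$ and $\mathrm{Mod}^\theta$ factorise. Translations of $\mathbb A^1$ act on these spaces, and so does the smooth group scheme of jets of $M$ along the divisor. All of this is compatible with $\pi$ and $s$. The spaces are defined for any smooth curve and are étale local on the curve.

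**(Z2)** The fibre $Z^\theta_0$ consists of the pairs $(g,m)\in\mathrm{Gr}_{U^-}\times\mathrm{Gr}_M^{+,\theta}$ for which the position of $m$ relative to $q(g)$ lies in some $\mathrm{Gr}_M^{+,\eta}$. This position is the defect, and $\pi(g,m)=m$. The locus without defect is given by $m=q(g)$, and this description also holds in families.

The points of $Z^\theta$ having a defect of degree $\theta$ form the closed subset
$$\Sigma\cong\mathbb A^1\times\mathrm{Gr}_M^{+,\theta},$$
which is the image of $s$ over the main diagonal. At every other point, all defects have degree $<\theta$.

**(Z3)** A central cocharacter of $M$ contracts $Z^\theta$ onto $s(\mathrm{Mod}^\theta)$. By the contraction principle, which holds for all our coefficients, $\pi_!\mathrm{IC}\cong s^!\mathrm{IC}$.

**(Z4)** Consider the open substack of $\widetilde{\mathrm{Bun}}_P\times_{\mathrm{Bun}_G}\mathrm{Bun}_{P^-}$ on which the two reductions are generically transversal. It is the union of the zastava spaces of $X$, twisted by the $M$-bundle of the $P^-$-reduction. Smooth-locally the twist can be trivialised, preserving defects.

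By (Z1), the complexes $C_\theta$ and $C^!_\theta$ are spherical. So are the other complexes on $\mathrm{Gr}_M$ considered below.

### 2.3. Reduction of coefficients

A bounded complex of finitely generated $R$-modules lies in degrees $\le m$ if all its derived reductions modulo maximal ideals do. The same holds for degrees $\ge m$. Apply this to stalks and costalks along strata. It shows that an extension of the shifted constant sheaf is $\mathrm{IC}$ as soon as all its reductions are IC sheaves. We deduce:

**(R)** If $\mathrm{IC}\otimes k\cong\mathrm{IC}_k$ for all $k$, then $\mathrm{IC}$ is self-dual. If two varieties have this property, so does their product, and its IC sheaf is the external product.

## 3. Local structure and a dimension estimate

**Lemma 4.** *Let $y$ be a point of $\widetilde{\mathrm{Bun}}_P$ or of $Z^\theta$, with defects $\nu_1,\dots,\nu_r$. Then $y$ is smoothly equivalent to the point $(s_0(t^{\nu_i}))_i$ of $\prod_iZ^{\bar\nu_i}$.*

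*Proof.* The map $\mathrm{Bun}_{P^-}\to\mathrm{Bun}_G$ is smooth at $\mathcal E$ whenever $H^1(X,(\mathfrak g/\mathfrak p^-)_{\mathcal E})=0$. This holds on $\mathbb P^1$ when the induced $M$-bundle is trivial. So by (Z4) it suffices to treat $y\in\widetilde{\mathrm{Bun}}_P$. We may assume $r\ge1$. Let $x_1,\dots,x_r$ be the defect points.

By [DS], the bundle $\mathcal E_G$ has $B^-$-reductions for which the line bundles of all positive roots have arbitrarily large degree. Hence it has a $P^-$-reduction $\mathcal E$ with
$$H^1\big(X,(\mathfrak g/\mathfrak p^-)_{\mathcal E}(-\textstyle\sum x_i)\big)=0.$$
Evaluation at the $x_i$ is then smooth, hence open, near $\mathcal E$ in the space of reductions. So we may also assume that $\mathcal E$ is transversal to the saturation of $y$ at each $x_i$.

By (Z4), $y$ is smoothly equivalent to a point of a zastava space of $X$. Near $x_i$ the two transversal reductions split $\mathcal E_G$. So the part of this point at $x_i$ is $s(m_i)$, with $m_i\in\mathrm{Gr}_M^{\nu_i}$. The remaining part has no defect and contributes a smooth factor. Now apply factorisation, choose étale coordinates at the $x_i$, and move $m_i$ to $t^{\nu_i}$ by the jet group. ∎

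Let $\theta\neq0$. By translation equivariance, the $*$- and $!$-restrictions of $\mathrm{IC}$ to $\Sigma$ are
$$R_{\mathbb A^1}\boxtimes C_\theta\qquad\text{and}\qquad R_{\mathbb A^1}[2]\boxtimes C_\theta^!.\tag{1}$$
They lie in perverse degrees $\le-1$ and $\ge1$ respectively. Therefore
$$C_\theta\in{}^pD^{\le-2},\qquad C^!_\theta\in{}^pD^{\ge2}.\tag{2}$$

Define two complexes on $\mathrm{Mod}^\theta$:
$$\mathcal A^\theta=\pi_!\mathrm{IC}\cong s^!\mathrm{IC},\qquad\mathring{\mathcal A}^\theta=(\pi|_{\mathring Z^\theta})_!R[d(\theta)].$$
A subscript $0$ denotes the $*$-fibre over $0\in\mathbb A^\theta$.

**Lemma 5.** *The complex $\mathring{\mathcal A}^\theta_0$ lies in ${}^pD^{\le0}$. The cone of the natural map $\mathring{\mathcal A}^\theta_0\to\mathcal A^\theta_0$ lies in ${}^pD^{\le-2}$.*

*Proof.* By (S2) it suffices to bound the compactly supported cohomology of $\mathrm{IC}$ on each $\pi^{-1}(S^\mu_M)\subset Z_0^\theta$. Cut this set into pieces on which $g\in S^{\mu'}$ and the defect is $\nu$. Then $\bar\mu'=\theta-\bar\nu$.

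On such a piece, $g$ lies in $S^{\mu'}\cap S_-^0$. For fixed $g$, the point $m$ lies in a translate of $\mathrm{Gr}^\nu_M\cap S_M^{\mu-\mu'}$. By (S1), twice the dimension of the piece is at most
$$\langle2\rho,\mu'\rangle+h(\nu+\mu-\mu')=d(\mu')+h(\nu)+h(\mu).$$

If $\nu=0$, the stalks of $\mathrm{IC}$ lie in degree $-d(\mu')$. If $\nu\ne0$, Lemma 4 with $r=1$ identifies them with $(C_{\bar\nu})_{t^\nu}[d(\mu')]$. By (2), they then lie in degrees $\le-d(\mu')-h(\nu)-2$.

So the piece contributes in degrees $\le h(\mu)$ if $\nu=0$, and in degrees $\le h(\mu)-2$ otherwise. ∎

## 4. Fusion and comultiplication

Let $\mathsf D=\bigoplus_{\theta\in\Theta}\mathsf D_\theta$ be the distribution algebra of $\check U$, with the conjugation action of $\check M$. It is the graded dual of $R[\check U]$. Its comultiplication is the transpose of multiplication in $R[\check U]$.

Let $\theta=\theta_1+\dots+\theta_n$, where zero summands are allowed. Define
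$$a:\mathbb A^n\to\mathbb A^\theta,\qquad a(x_1,\dots,x_n)=\sum\theta_ix_i.$$
Consider a divisor $\sum\eta_jy_j$ with the $y_j$ distinct. By factorisation, Lemma 5 and the Künneth formula in top degree, the stalk of $H^0F(\mathring{\mathcal A}^\theta)$ there is $\bigotimes_jH^0F(\mathring{\mathcal A}_0^{\eta_j})$. We make this identification on unshifted cohomology. The degrees involved are $\langle2\rho,\mu\rangle$ with $\mu$ in the coroot lattice. They are even, so no signs occur.

**Proposition 6.** *There are isomorphisms $\epsilon_\eta:{}^pH^0(\mathring{\mathcal A}^\eta_0)\cong\mathcal S_M(\mathsf D_\eta)$ for $\eta\in\Theta$, and for each $(\theta_1,\dots,\theta_n)$ a morphism*
$$\psi:a^*\mathring{\mathcal A}^\theta\to\mathcal S_M(\mathsf D_{\theta_1},\dots,\mathsf D_{\theta_n}),$$
*with the following property. At a point $(x_i)$ over $\sum\eta_jy_j$, the stalk of $H^0F(\psi)$ is the tensor product of the comultiplication maps*
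$$\mathsf D_{\eta_j}\to\bigotimes_{i:\,x_i=y_j}\mathsf D_{\theta_i}.$$

*Proof.* **Step 1: deep coweights.** Call $\lambda\in2X_*(T)$ *deep* if it is orthogonal to the roots of $M$ and $\langle\alpha,\lambda\rangle\le-c$ for all roots $\alpha$ of $U$. Sums of deep coweights are deep. Let $v_\lambda\in V(\lambda)$ be the lowest weight vector given by the canonical generator of the stalk of $\mathcal J_\lambda$ at $t^\lambda$.

We choose $c>0$ so large that the following hold for all deep $\lambda$ and all $\eta\le\theta$.

* (i) $t^\lambda\mathring Z^\eta_0\subset U^-[[t]]\,t^\lambda$.
* (ii) The map $u\mapsto uv_\lambda$ is an isomorphism of $\check M$-modules $\mathsf D_\eta\to(V(\lambda)\otimes R_{-\lambda})_\eta$.

Condition (i) can be met because $\mathring Z_0^\eta\subset\mathrm{Gr}_{U^-}$ has finite type and the groups $t^{-\lambda}U^-[[t]]t^\lambda$ exhaust $U^-((t))$.

The map in (ii) is equivariant and onto, because $Rv_\lambda$ is stable under the opposite parabolic and generates the Weyl module. Injectivity can be checked in characteristic zero. There the kernel of $\mathsf D\to V(\lambda)$ is generated by the singular vectors $e_i^{1-\langle\alpha_i,\lambda\rangle}$ of the parabolic Verma module, for the simple roots $\alpha_i$ outside $M$. For large $c$ it therefore vanishes in degrees $\le\theta$.

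**Step 2: construction of $\psi$.** Choose deep $\lambda_1,\dots,\lambda_n$ with sum $\lambda$. Put
$$\tau=\prod_i(t-x_i)^{\lambda_i},\qquad\mathcal J=\mathcal S_G(V(\lambda_1),\dots,V(\lambda_n)).$$
In the Beilinson–Drinfeld Grassmannian over $\mathbb A^n$, let $\Omega$ consist of the points
$$\prod_\alpha u_{-\alpha}(f_\alpha)\cdot\tau .$$
Here $\alpha$ runs over the roots of $U$, ordered by height, and $f_\alpha$ is a polynomial of degree $<-\langle\alpha,\lambda\rangle$.

The variety $\Omega\cong\mathbb A^n\times\mathbb A^{-d(\lambda)}$ is closed in $\tau\,\mathrm{Gr}_{U^-}$, so it is locally closed in the Grassmannian of $G$. Its fibre over $0$ is
$$\Omega_0=U^-[[t]]t^\lambda=S_-^\lambda\cap\mathrm{Gr}^\lambda,$$
which is dense in $\mathrm{Gr}^\lambda$. Its other fibres are products of such sets. Thus $\Omega$ is dense and locally closed in the support of $\mathcal J$, hence open in it.

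Since $\Omega$ is smooth, the intermediate extension property in (S3) gives $\mathcal J|_\Omega=R[-d(\lambda)]$. Extension by zero gives a morphism
$$R_\Omega[-d(\lambda)]\to\mathcal J.\tag{3}$$

Apply $\mathrm{CT}$ to (3) and translate by $\tau^{-1}$. Then restrict to the closed locus where the induced modification of the $M/[M,M]$-bundle is $\sum\theta_ix_i$. By (Z2) and (i), the source becomes $a^*\mathring{\mathcal A}^\theta$. By (S4), the target becomes the restriction of
$$\mathcal S_M\big(V(\lambda_1)\otimes R_{-\lambda_1},\dots,V(\lambda_n)\otimes R_{-\lambda_n}\big).$$
By (ii), this has $\mathcal S_M(\mathsf D_{\theta_1},\dots,\mathsf D_{\theta_n})$ as a direct summand, and that summand is supported on the closed locus. Projecting onto it defines $\psi$.

**Step 3: one point.** Take $n=1$ and $\theta_1=\eta$. The fibre of $\psi$ at $0$ induces a map
$$\epsilon_{\eta,\lambda}:{}^pH^0(\mathring{\mathcal A}^\eta_0)\to\mathcal S_M(\mathsf D_\eta).$$
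By (S2), its weight $\mu$ component is
$$H_c^{\langle2\rho,\mu\rangle}(\Omega_0\cap S^{\lambda+\mu},R)\to H_c^{\langle2\rho,\mu\rangle}(\mathrm{Gr}^\lambda\cap S^{\lambda+\mu},R).$$
The complement of $\Omega_0$ in $\mathrm{Gr}^\lambda$ is covered by the $S_-^{\lambda'}$ with $\lambda'>\lambda$. By (S1), it meets $S^{\lambda+\mu}$ in dimension at most $\langle\rho,\mu\rangle-1$. Hence $\epsilon_{\eta,\lambda}$ is an isomorphism.

**Step 4: the stalks.** Over $0\in\mathbb A^n$, the complex $\mathcal J_0$ is perverse and $\mathrm{Gr}^\lambda$ is open in its support. So the fibre of (3) factors as
$$R_{\Omega_0}[-d(\lambda)]\to\mathcal J_\lambda\to\mathcal J_0.$$
The second arrow is a morphism of $\check G$-modules $V(\lambda)\to\bigotimes V(\lambda_i)$.

This morphism sends $v_\lambda$ to $\bigotimes v_{\lambda_i}$. Indeed, the weight $\lambda$ part of $F(\mathcal J)$ is the restriction of $\mathcal J$ to the section $\tau\subset\Omega$, suitably shifted. Its constant section $1$ equals $\bigotimes v_{\lambda_i}$ over distinct points, hence everywhere.

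For $u\in\mathsf D$, the vector $uv_\lambda$ therefore maps to the iterated coproduct of $u$ applied to $\bigotimes v_{\lambda_i}$. This proves the stalk formula at $0$, with $\epsilon_{\theta,\lambda}$ as the identification.

At any other point, factorise and apply this computation at each $y_j$. Near $y_j$, the loop $\tau$ is $(t-y_j)^{\lambda_{(j)}}$ times an element of $T[[t-y_j]]$, where $\lambda_{(j)}=\sum_{x_i=y_j}\lambda_i$. This connected group acts trivially on the cohomology groups involved. So the stalk formula holds with the identifications $\epsilon_{\eta_j,\lambda_{(j)}}$.

**Step 5: independence of $\lambda$.** Apply the construction to $(\theta_1,\theta_2)=(\eta,0)$ and deep coweights $(\lambda,\lambda')$. By translation equivariance, $H^0F(\psi)$ is a morphism of constant sheaves on $\mathbb A^2$. By Step 4, its stalk is $\epsilon_{\eta,\lambda}$ off the diagonal and $\epsilon_{\eta,\lambda+\lambda'}$ on it. Exchanging $\lambda$ and $\lambda'$, we obtain
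$$\epsilon_{\eta,\lambda}=\epsilon_{\eta,\lambda+\lambda'}=\epsilon_{\eta,\lambda'}.$$
This common map is $\epsilon_\eta$. ∎

## 5. Proof of Theorem 2

Put $\mathcal B^\theta=F(\mathcal A^\theta)$, a complex on $\mathbb A^\theta$. We prove three statements together, by induction on $\theta$:

* $\mathcal B^\theta$ is concentrated in degree $0$;
* part (2) of the theorem holds for $\theta$;
* $\mathrm{IC}\otimes k\cong\mathrm{IC}_k$ on $Z^\theta$, for all $k$.

The case $\theta=0$ is trivial. Let $\theta\ne0$. By induction and (R), the complex $\mathrm{IC}$ on $Z^\theta$ factorises over disjoint divisors. Hence so do $\mathcal A^\theta$ and $\mathcal B^\theta$.

**Step 1: $\mathcal B^\theta$ is a sheaf.** By Lemma 5 and Proposition 6, for every $\eta$ the complex $\mathcal B^\eta_0$ lies in degrees $\le0$, and $H^0(\mathcal B^\eta_0)=\mathsf D_\eta$. This module is free. By factorisation and induction, $\mathcal B^\theta$ is therefore a sheaf away from the main diagonal. It lies in degrees $\le0$ everywhere.

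Let $i$ be the inclusion of the main diagonal and $j$ that of its complement. By (Z3) and (1),
$$i^!\mathcal B^\theta\cong R_{\mathbb A^1}[2]\otimes F(C^!_\theta).$$
By (2) and (S2), this lies in degrees $\ge0$. So does $j_*j^*\mathcal B^\theta$. The triangle
$$i_*i^!\mathcal B^\theta\to\mathcal B^\theta\to j_*j^*\mathcal B^\theta$$
shows that $\mathcal B^\theta$ is a sheaf. It equals $H^0F(\mathring{\mathcal A}^\theta)$, and its stalk at $\sum\eta_jy_j$ is $\bigotimes_j\mathsf D_{\eta_j}$.

**Step 2: splitting $\mathcal B^\theta$.** Write $\check U$ as a product of root subgroups. This gives
$$R[\check U]=R[z_\beta],$$
with one homogeneous coordinate for each weight $\beta$ of $\check{\mathfrak u}$. The monomials $z^K$, for $K\in\mathrm{Kos}(\eta)$, form a basis of $\mathsf D_\eta^*$.

For $K\in\mathrm{Kos}(\theta)$ with multiplicities $n_\beta$, put
$$\mathbb A^K=\prod_\beta\operatorname{Sym}^{n_\beta}\mathbb A^1\cong\mathbb A^{\#K}.$$
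Let $a_K:\mathbb A^K\to\mathbb A^\theta$ be the finite map given by adding divisors. List $K$ as $\beta_1,\dots,\beta_n$ and take $\theta_i=\bar\beta_i$. Then $a=a_K\circ r$, where $r:\mathbb A^n\to\mathbb A^K$ is the quotient map.

Pair $H^0F(\psi)$ with $z_{\beta_1}\otimes\dots\otimes z_{\beta_n}$. This gives a morphism $a^*\mathcal B^\theta\to R$. By Proposition 6, its stalk at $(x_i)$ is the functional $\bigotimes_jz^{K_j}$, where $K_j$ is the multiset of those $\beta_i$ with $x_i=y_j$.

This functional depends only on the image of $(x_i)$ in $\mathbb A^K$. So the adjoint map $a_K^*\mathcal B^\theta\to r_*R$ lands in the subsheaf $R\subset r_*R$. We obtain a morphism $\phi_K:\mathcal B^\theta\to a_{K*}R$.

The sum of these morphisms is an isomorphism:
$$\mathcal B^\theta\xrightarrow{\ \sim\ }\bigoplus_{K\in\mathrm{Kos}(\theta)}a_{K*}R_{\mathbb A^K}.\tag{4}$$
Indeed, the fibre of $\bigsqcup_K\mathbb A^K$ over $\sum\eta_jy_j$ is $\prod_j\mathrm{Kos}(\eta_j)$. The components of the stalk map are the functionals $\bigotimes_jz^{K_j}$, and these form a basis of the dual of $\bigotimes_j\mathsf D_{\eta_j}$.

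Let $i_0$ be the inclusion of the origin, or of the fibre over it. Since $a_K^{-1}(0)$ is a single point of the smooth variety $\mathbb A^K$, (4) gives
$$F(C^!_\theta)\cong i_0^!\mathcal B^\theta\cong\bigoplus_{K\in\mathrm{Kos}(\theta)}R[-2\#K].\tag{5}$$
By (S2), the odd perverse cohomology of $C_\theta^!$ vanishes. Moreover ${}^pH^{2n}(C^!_\theta)=\mathcal S_M(W_n)$, where $W_n$ is free over $R$ with basis $\{c_K:\#K=n\}$. Here $c_K$ is the class of the origin in $\mathbb A^K$.

**Step 3: the action of $\check M$.** The splitting (4) depends on the coordinates, so we identify $W_n$ by a separate equivariant map. Let $\theta=\theta_1+\dots+\theta_n$ with all $\theta_i\neq0$.

By Lemma 5 and factorisation, the cone of $a^*\mathring{\mathcal A}^\theta\to a^*\mathcal A^\theta$ lies in ${}^pD^{\le-2}$ on every fibre over $\mathbb A^n$. Hence it lies in ${}^pD^{\le n-2}$. The target of $\psi$ lies in perverse degree $n$. So $\psi$ extends uniquely to $a^*\mathcal A^\theta$.

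The target is supported on the pullback of $\mathrm{Mod}^\theta$, because each $\mathcal S_M(\mathsf D_{\theta_i})\cong{}^pH^0(\mathring{\mathcal A}^{\theta_i}_0)$ is supported on $\mathrm{Gr}_M^{+,\theta_i}$. By adjunction we get
$$\mathcal A^\theta\to a_*\mathcal S_M(\mathsf D_{\theta_1},\dots,\mathsf D_{\theta_n}).$$

Apply ${}^pH^{2n}i_0^!$ to this map. On the fusion product, local acyclicity gives $i_0^*[-2n]\cong i_0^!$. This isomorphism is cup product with the class of the origin, so it is compatible with $F$. Summing over all ordered decompositions of $\theta$ into $n$ nonzero parts, we obtain a morphism of $\check M$-modules
$$\Psi:W_n\to\mathsf D^{\otimes n}.$$

To compute $\Psi$, pair it with $z^{L_1}\otimes\dots\otimes z^{L_n}$, where $L_i\in\mathrm{Kos}(\theta_i)$. Let $L$ be the union of the multisets $L_i$. Define $r:\mathbb A^n\to\mathbb A^L$ by $(x_i)\mapsto\sum L_ix_i$. Comparing stalks using Proposition 6, we see that the resulting morphism $\mathcal B^\theta\to a_*R$ is
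$$\mathcal B^\theta\xrightarrow{\phi_L}a_{L*}R\to a_{L*}r_*R.$$

On $H^{2n}i_0^!$ this vanishes unless $\#L=n$. If $\#L=n$, each $L_i$ is a single weight. The map then kills $c_K$ for $K\ne L$, and sends $c_L$ to $\deg r=\prod_\beta n_\beta!$.

Let $e_\beta\in\mathsf D$ be dual to $z_\beta$ with respect to the monomial basis. These elements form a basis of $\check{\mathfrak u}\subset\mathsf D$. For $K=\{\beta_1,\dots,\beta_n\}$ we have shown that
$$\Psi(c_K)=\sum_{\sigma\in S_n}e_{\beta_{\sigma(1)}}\otimes\dots\otimes e_{\beta_{\sigma(n)}}.$$

Since $R$ is a domain of characteristic zero, both $\Psi$ and the symmetrisation map $(\operatorname{Sym}^n\check{\mathfrak u})_\theta\to\mathsf D^{\otimes n}$ are injective. They are $\check M$-equivariant and have the same image. This proves part (2).

**Step 4: reduction to $k$.** Outside $\Sigma$, all defects have degree $<\theta$. So $\mathrm{IC}\otimes k\cong\mathrm{IC}_k$ there, by Lemma 4, induction and (R).

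By (2), $C_\theta\otimes k\in{}^pD^{\le-2}$. By (5), the complex $F(C_\theta^!\otimes k)$ lies in degrees $\ge2$, so $C_\theta^!\otimes k\in{}^pD^{\ge2}$. By (1), the complex $\mathrm{IC}\otimes k$ satisfies the strict support and cosupport conditions along $\Sigma$. It is therefore $\mathrm{IC}_k$. This completes the induction.

Parts (1) and (3) now follow from Lemma 4 and (R). For the shift in (3), Riemann–Roch gives $\dim_y\widetilde{\mathrm{Bun}}_P=b(y)+\sum_id(\nu_i)$. ∎

## 6. Proof of Theorem 1

We give the proof over $R$. The same proof works over $k$.

### 6.1. Conventions

Let $\mathcal E$ and $\mathcal E'$ be bundles identified away from $x$. Trivialising $\mathcal E$ on the disc at $x$ turns $\mathcal E'$ into a point of the affine Grassmannian. We denote this point, which is defined up to the arc group, by $\mathrm{pos}(\mathcal E,\mathcal E')$.

At $(\mathcal E_G,\mathcal E_M,\kappa)\in Y$, the two convolutions are given as follows:

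* $V\star_G\mathrm{IC}$ integrates $\mathrm{IC}(\mathcal E_G',\mathcal E_M,\kappa)\otimes\mathcal S_G(V)(\mathrm{pos}(\mathcal E_G,\mathcal E'_G))$ over the modifications $\mathcal E_G'$ at $x$;
* $W\star_M\mathrm{IC}$ integrates $\mathrm{IC}(\mathcal E_G,\mathcal E_M',\kappa)\otimes\mathcal S_M(W)(\mathrm{pos}(\mathcal E'_M,\mathcal E_M))$ over the modifications $\mathcal E_M'$ at $x$.

Each is a proper pushforward, along a Hecke correspondence, of a twisted external product of $\mathrm{IC}$ with a spherical perverse sheaf.

A point $y\in Y$ has an arbitrary $M$-dominant defect $\nu_0$ at $x$, and nonzero defects $\nu_1,\dots,\nu_r$ elsewhere. Put
$$e(y)=b(y)+\sum_{i=0}^rh(\nu_i).$$
Fixing the component of the saturation and the coweights $\nu_i$ defines a stratum of dimension $e(y)+r$.

For $\theta\in\pi_1(M)$, the points with $r=0$ and $\bar\nu_0=\theta$ form a locus $Y_\theta$. It is a bundle over $\mathrm{Bun}_P$ whose fibre is the degree $\theta$ component of $\mathrm{Gr}_M$. It is open in the closed locus $\{\bar\nu_0\in\theta+\Theta\}$. For $W$ of degree $\theta$, let
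$$\mathcal P(W)=R_{\mathrm{Bun}_P}[\dim]\,\tilde\boxtimes\,\mathcal S_M(W),$$
a perverse sheaf on $Y_\theta$.

### 6.2. Estimates

**Lemma 7.** *Let $\mathcal K$ be either $W\star_M\mathrm{IC}$, or $V\star_G\mathrm{IC}$ with $W=V|_{\check M}$.*

* *(a) On a stratum with $r\ge1$, we have $i^*\mathcal K\in{}^pD^{\le-1}$ and $i^!\mathcal K\in{}^pD^{\ge1}$.*
* *(b) On $Y_\theta$, there is a natural map $\mathcal P(W_\theta)\to i^*\mathcal K$ whose cone lies in ${}^pD^{\le-2}$.*
* *(c) On $Y_\theta$, we have $i^!\mathcal K\in{}^pD^{\ge0}$. If $\mathcal K=W\star_M\mathrm{IC}$ and $W_\theta=0$, then $i^!\mathcal K\in{}^pD^{\ge2}$.*

*In particular, $\mathcal K$ is perverse.*

*Proof.* Fix $y\in Y$. Cut the convolution fibre over $y$ according to the defect $\nu'$ at $x$ of the modified point $y'\in\widetilde{\mathrm{Bun}}_P$. Put $\delta=0$ if $\nu'=0$, and $\delta=2$ otherwise. By Theorem 2(3) and (2), the stalk $\mathrm{IC}_{y'}$ lies in degrees $\le-e(y')-2r-\delta$.

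We claim that this part of the fibre contributes to $\mathcal K_y$ only in degrees
$$\le-e(y)-2r-\delta.\tag{6}$$

*The case of $M$.* Fix also the type $\lambda$ of the modification. By (S1), twice the dimension of the piece is at most $h(\nu'+\lambda-\nu_0)$. The stalks of $\mathcal S_M(W)$ on it lie in degrees $\le-h(\lambda)$. Since $e(y')-e(y)=h(\nu'-\nu_0)$, we get (6).

*The case of $G$.* Let $w_M$ be the longest element of the Weyl group of $M$. Trivialise the saturation of $y$ on the disc so that $\mathcal E_M$ is the point $m=t^{w_M\nu_0}$. A modification $\mathcal E_G'$ is then a point $g\in\mathrm{Gr}_G$, and $\nu'$ is the position of $m$ relative to $q(g)$. Thus $q(g)\in m\,\mathrm{Gr}_M^{-w_M\nu'}$.

It follows that $g\in S^\mu$ for some $\mu\le w_M(\nu_0-\nu')$, in the dominance order of $M$. Also $b(y')=b(y)+d(\mu)$. Hence
$$\langle2\rho,\mu\rangle=d(\mu)+h(\mu)\le d(\mu)+h(\nu'-\nu_0)=e(y')-e(y).$$
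On $S^\mu\cap\mathrm{Gr}^\lambda$, twice the dimension plus the top stalk degree of $\mathcal S_G(V)$ is at most $\langle2\rho,\mu\rangle$, by (S1). This gives (6).

*Upper bounds.* The stratum of $y$ has dimension $e(y)+r$. So (6) says that the contribution lies in perverse degrees $\le-r-\delta$. This proves the first half of (a).

Over $Y_\theta$, the part with $\nu'=0$ is open in the support of the integrand. For $M$, it contributes $\mathcal P(W_\theta)$ by definition. For $G$, it is the locus $q(g)=m$, on which $\mathrm{IC}$ is $R[b(y)+d(\theta)]$. By (S4) it again contributes $\mathcal P(W_\theta)$. The remaining parts have $\delta=2$. This proves (b).

*Lower bounds.* Suppose first that the representation is free over $R$, or that the coefficients are a field. Then the Verdier dual of its Satake sheaf is perverse, with the same support. Since $\mathrm{IC}$ is self-dual, $\mathbb D\mathcal K$ is a convolution of the same kind. The lower bounds follow from the upper bounds for $\mathbb D\mathcal K$.

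A general representation is an iterated extension of a free one and of representations killed by primes $p$. For the latter, Theorem 2(1) identifies the convolution over $R$ with the convolution over $\mathbb F_p$. The lower bounds are stable under extensions. ∎

### 6.3. The isomorphism

Put
$$W=V|_{\check M},\qquad \mathcal F=V\star_G\mathrm{IC},\qquad\mathcal G_\theta=W_\theta\star_M\mathrm{IC}.$$
The sheaf $\mathcal G_\theta$ is supported on $\{\bar\nu_0\in\theta+\Theta\}$, and its restriction to the open part $Y_\theta$ is $\mathcal P(W_\theta)$.

Consider a stratum with $r\ge1$, or a locus $Y_{\theta'}$ with $\theta'\ne\theta$. By Lemma 7, the lower bound for $i^!\mathcal G_\theta$ there exceeds the upper bound for $i^*\mathcal F$ by $2$. So $\operatorname{Hom}(i^*\mathcal F,i^!\mathcal G_\theta[m])=0$ for $m\le1$. By dévissage, restriction gives a bijection
$$\operatorname{Hom}(\mathcal F,\mathcal G_\theta)\xrightarrow{\sim}\operatorname{Hom}(\mathcal F|_{Y_\theta},\mathcal P(W_\theta))=\operatorname{End}\mathcal P(W_\theta),$$
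where the equality is Lemma 7(b). The dévissage is finite on each quasi-compact open subset of the supports. This suffices, because morphisms of perverse sheaves glue.

The identity endomorphisms therefore define a morphism, natural in $V$,
$$f:\mathcal F\to\mathcal G:=\bigoplus_\theta\mathcal G_\theta=W\star_M\mathrm{IC}.$$
Let $\mathcal C$ be its cone.

* On $Y_\theta$, the map ${}^pH^0(i^*f)$ is an isomorphism and ${}^pH^{-1}(i^*\mathcal G)=0$, by Lemma 7(b). So $i^*\mathcal C\in{}^pD^{\le-2}$. By Lemma 7(c), $i^!\mathcal C\in{}^pD^{\ge-1}$.
* On a stratum with $r\ge1$, Lemma 7(a) gives $i^*\mathcal C\in{}^pD^{\le-1}$ and $i^!\mathcal C\in{}^pD^{\ge0}$.

Suppose that $\mathcal C\ne0$. Then some nonempty open subset of its support lies in one of these pieces. On that subset the $*$- and $!$-restrictions of $\mathcal C$ agree and are nonzero. This contradicts the bounds, so $f$ is an isomorphism.

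Finally, let $P=B$. Convolution with the character $\mu$ of $\check T$ twists the $T$-bundle at $x$, so it carries $\mathrm{IC}$ to $\mathrm{IC}_\mu$. This gives the last assertion of the theorem. ∎

## 7. Proof of Corollary 3

**(1)** For $P=B$, the variety $\mathrm{Gr}_M^{+,\theta}$ is a point. By (5) and duality, $C_\theta\cong\bigoplus_KR[2\#K]$. Now apply parts (1) and (3) of Theorem 2.

**(2)** Let $k$ be algebraically closed of characteristic $p$, good for $G$. Then $p$ is also good for $M$. We use three known results.

* For a simply connected semisimple group in good characteristic, the ring of functions on its Lie algebra has a good filtration [AJ, §4.4].
* Good filtrations pass to Levi subgroups [Ma] and to direct summands.
* In good characteristic, the stalks of the standard sheaf on $\mathrm{Gr}^\nu_M$ lie in degrees congruent to $h(\nu)$ modulo $2$ [AR, MR].

Apply the first two results to the simply connected cover of the derived group of $\check G_k$. The normalised invariant form pairs opposite Chevalley root vectors to $1$ or to a ratio of squared root lengths, up to sign. These numbers are invertible in $k$. So $\check{\mathfrak u}_k\cong(\check{\mathfrak u}_k^-)^*$, which is a direct summand of the coadjoint representation restricted to the Levi subgroup. Hence $\operatorname{Sym}^n\check{\mathfrak u}_k$ has a good filtration as an $\check M$-module.

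By Theorem 2 and duality, $C_\theta\otimes k$ has perverse cohomology only in even degrees. Each perverse cohomology sheaf is filtered by standard sheaves on orbits $\mathrm{Gr}_M^\nu$ with $\bar\nu=\theta$. The parity of $h(\nu)$ depends only on $\theta$. By the third result, the stalks of $C_\theta\otimes k$ lie in one parity.

By Theorem 2(3), the same holds for each stalk of $\mathrm{IC}\otimes k$. Any $p$-torsion in an integral stalk would produce cohomology over $k$ in two adjacent degrees. So there is none.

**(3)** Here $\check G=\mathrm{SO}_5$, and $\check M$ has the short simple root $\gamma$. Let $\beta$ be the long simple root and put $\theta=\bar\beta$. The weights of $\check{\mathfrak u}$ are $\beta$, $\beta+\gamma$ and $\beta+2\gamma$. The divided powers of $\operatorname{ad}e_\gamma$ carry $e_\beta$ to the other two Chevalley basis vectors, up to sign. So $\check{\mathfrak u}$ is the rank three Weyl module of $\check M$.

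The corresponding Schubert variety $Q\subset\mathrm{Gr}_M$ is the projective quadric cone, and the link of its vertex is $\mathbb{RP}^3$. Its standard sheaf is $\mathbb Z_Q[2]$. Theorem 2 gives $C^!_\theta=\mathbb Z_Q$, so $C_\theta$ is the dualising complex of $Q$. At the vertex,
$$H^{-2}(C_\theta)=H_1(\mathbb{RP}^3,\mathbb Z)=\mathbb Z/2.$$
By Theorem 2(3), this group occurs in a stalk of $\mathrm{IC}$ on $\widetilde{\mathrm{Bun}}_P$. ∎
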